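\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{notation}[equation]{Notation}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\HT}{\mathrm{HT}}
\newcommand{\crys}{\mathrm{crys}}
\newcommand{\et}{\mathrm{\acute{e}t}}
\newcommand{\tor}{\mathrm{tor}}
\newcommand{\tf}{\mathrm{tf}}
\newcommand{\Fil}{\mathrm{Fil}}
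\newcommand{\gr}{\mathrm{gr}}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\rank}{rank}

\title[Integral Hodge filtrations in arbitrary ramification]{Integral $p$-adic Hodge filtrations in low dimension and arbitrary ramification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a smooth proper formal scheme over a $p$-adic ring of integers which lifts to the Breuil--Kisin analogue of the second Witt vectors. We prove that in relative dimension at most $p$ its integral Hodge--de Rham spectral sequence is split degenerate, and that its special fiber determines its Hodge cohomology, torsion included. Earlier results needed a bound on the ramification index; ours needs none. An example of relative dimension $p+1$ shows that the bound on the dimension is optimal, both for the degeneration and for the formula computing the Hodge numbers.
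\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

How much of the Hodge cohomology of a smooth proper formal scheme $\cX$ over a $p$-adic ring of integers $\cO_K$ can be recovered from its special fiber $\cX_0$? Here $K$ is a complete discretely valued extension of $\mathbb{Q}_p$, with perfect residue field $\kappa$ and ramification index $e$.

Li \cite{Li} proposed a candidate for the Hodge numbers $h^{i,j}(X)$ of the generic fiber $X$. The reduction modulo $p$ of the torsion-free quotient of $H^{i+j}_{\crys}(\cX_0/W(\kappa))$ is a subquotient of $H^{i+j}_{\dR}(\cX_0/\kappa)$, so it inherits a Hodge filtration. The dimension of the $i$-th graded piece is the \emph{virtual Hodge number} $\mathfrak{h}^{i,j}(\cX_0)$. Following loc.\ cit., the Hodge--de Rham spectral sequence of $\cX$ is called \emph{split degenerate} if all the maps $H^n(\cX,\Omega^{\geq i})\to H^n_{\dR}(\cX/\cO_K)$ are split injections.

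Let $\mathfrak{S}=W(\kappa)[\![u]\!]$, and let $E\in\mathfrak{S}$ be the Eisenstein polynomial of a uniformizer $\pi$. Li proved split degeneration, and the equality $\mathfrak{h}^{i,j}(\cX_0)=h^{i,j}(X)$, when $\cX$ lifts to $\mathfrak{S}/(E^2)$ and $e(\dim\cX_0+1)<p-1$ \cite[Theorem 1.1]{Li}. Under the same lifting hypothesis, Li--Liu \cite[Theorem 1.6]{LL} obtained the equality for $e(i+j)\leq p-1$, and showed that $\cX_0$ determines all the $h^{i,j}(X)$ if $e(\dim\cX_0-1)\leq p-1$. The unramified case goes back to Fontaine--Messing \cite{FM} and Kato \cite{Ka}. We show that the ramification index plays no role.

\begin{theorem}[Main Theorem]\label{main}
Let $p$ be any prime and let $\cX$ be a smooth proper formal scheme over $\cO_K$. Suppose that
\begin{enumerate}
\item $\cX$ lifts to $\mathfrak{S}/(E^2)$; and
\item $\dim\cX_0\leq p$.
\end{enumerate}
Then $\cX$ has split degenerate Hodge--de Rham spectral sequence, and
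\[
\mathfrak{h}^{i,j}(\cX_0)=h^{i,j}(X)\quad\text{for all } i,j.
\]
Furthermore, $H^n_{\dR}(\cX/\cO_K)\simeq H^n_{\crys}(\cX_0/W(\kappa))\otimes\cO_K$ for all $n$, and each $H^j(\cX,\Omega^i)$ is isomorphic to the base change of a $\Z_p$-module that depends only on $\cX_0$.
\end{theorem}

The range $\dim\cX_0\leq p$ is exactly that of the theorem of Deligne--Illusie \cite{DI}. In higher dimension the conclusions persist in low degrees. The isomorphisms in both theorems are abstract isomorphisms of modules.

\begin{theorem}\label{truncated}
Let $\cX$ be a smooth proper formal scheme over $\cO_K$, of any dimension, which lifts to $\mathfrak{S}/(E^2)$.
\begin{enumerate}
\item For $n\leq p$ and all $i$, the map $H^n(\cX,\Omega^{\geq i})\to H^n_{\dR}(\cX/\cO_K)$ is a split injection. The corresponding map for the reduction of $\cX$ modulo any power of $\pi$ is injective.
\item We have $\mathfrak{h}^{i,j}(\cX_0)=h^{i,j}(X)$ for $i+j\leq p-1$.
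\item The module $H^n_{\dR}(\cX/\cO_K)$ is isomorphic to $H^n_{\crys}(\cX_0/W(\kappa))\otimes\cO_K$ for $n\leq p$, and to $H^n_{\et}(X_{\overline K},\Z_p)\otimes\cO_K$ for $n\leq p-1$.
\end{enumerate}
\end{theorem}

As in \cite{Li}, we compare the Hodge--Tate and de Rham specializations of the prismatic cohomology of Bhatt--Scholze \cite{BS}. The earlier proofs rest on structure theorems for prismatic cohomology \cite{Min,LL} that fail for general $\cX$ when $e$ is large. Our observation is that the lifting hypothesis itself forces such a structure theorem. Roughly speaking, the Hodge--Tate decomposition makes the first $u$-torsion that appears modulo a power of $p$ large, while the Frobenius keeps it small. The first estimate is in the spirit of the length count in \cite[Th\'eor\`eme 4.1.2]{DI}. The second is a form of the height bound of Li--Liu \cite[Remark 1.5(2)]{LL}. The two are incompatible below degree $p$. In degree $p$ they force the Frobenius to be surjective on the torsion, as in the boundary case \cite[Theorem 1.4(3)]{LL}. We handle that degree by first removing the \'etale cohomology of the special fiber.

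Condition (1) of Theorem \ref{main} cannot be dropped, by \cite[Section 4]{Li}. As for condition (2), Petrov \cite{Pe} found smooth projective schemes of relative dimension $p+1$ over the Witt vectors whose special fibers have non-degenerate Hodge--de Rham spectral sequence. This already rules out split degeneration in dimension $p+1$. In the last section we show that the formula for the Hodge numbers also fails at the first possible place.

\begin{theorem}\label{example}
For every prime $p$ there is a smooth projective scheme $\cX$ of relative dimension $p+1$ over $W=W(\overline{\F}_p)$ such that $H^p_{\dR}(\cX/W)\to H^p(\cX,\cO_\cX)$ is not surjective and
\[
\mathfrak{h}^{0,p}(\cX_0)<h^{0,p}(X).
\]
\end{theorem}

The base change of this scheme to any $\cO_K\supset W$ lifts to $\mathfrak{S}$. Hence, for every $p$ and every $e$, the bounds in Theorem \ref{main} and in Theorem \ref{truncated}(1),(2) are optimal. The construction uses Petrov's idea of comparing equivariant coherent and de Rham cohomology of a power of a supersingular elliptic curve, applied here to a class which is not torsion.

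\section{Preliminaries on perfect complexes over valuation rings}

This section collects the linear algebra we need. It is a variant of \cite[Section 2]{Li} suited to non-discrete valuations.

\begin{notation}
We work in derived $\infty$-categories, so cones are functorial. Tensor products of complexes are derived, and $P/a$ is the cone of $a\colon P\to P$. Subscripts $\tor$ and $\tf$ denote the torsion submodule and the torsion-free quotient.

Let $V\supset\Z_p$ be a valuation ring of rank one, with residue field $k$ and valuation $v$ satisfying $v(p)=1$. It is coherent, and matrices over it have Smith normal forms. Thus a perfect $V$-complex is a finite direct sum of \emph{elementary} complexes: $V[-i]$, and $[V\xrightarrow{a}V]$ in degrees $i,i+1$ with $a$ a nonzero non-unit. We say that these \emph{start in degree $i$}. A finitely presented torsion module is of the form $\bigoplus V/a_j$, and its \emph{length} $\ell=\sum v(a_j)$ is additive in exact sequences \cite[\S7.10]{CK}. We use the same facts for rank one valuation rings of characteristic $p$.
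\end{notation}

\begin{definition}
For a perfect $V$-complex $P$ and $0\leq m\leq\infty$, let
\[
B^i_m(P)\subset Z^i(P)\subset H^i(P\otimes k)
\]
be the images of $H^i(P)[p^m]$ and of $H^i(P)$.
\end{definition}

By inspection of elementary complexes, $\rank H^i(P)=\dim Z^i(P)/B^i_\infty(P)$. If $H^i(P)_{\tor}$ is a sum of modules $V/p^m$ with $m$ an integer, then $V/p^m$ occurs $\dim B^i_m(P)/B^i_{m-1}(P)$ times. For the dual complex we have
\begin{equation}\label{duality}
\begin{gathered}
Z^i(P)=B^{-i}_\infty(P^\vee)^\perp,\qquad H^i(P)_{\tor}\simeq H^{1-i}(P^\vee)_{\tor},\\
\ell H^i(P/a)=\ell H^{-i}(P^\vee/a)\quad (a\neq0).
\end{gathered}
\end{equation}

\begin{definition}
A map $F\to P$ of perfect $V$-complexes is \emph{$n$-pure} if $H^i(F/a)\to H^i(P/a)$ is injective for all $i\leq n$ and all nonzero $a\in V$. A finite filtration of $P$ by perfect complexes is \emph{$n$-pure} if every $\Fil^j\to P$ is.
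\end{definition}

If $Q$ is the cone of $F\to P$, then $n$-purity says that the connecting maps $H^i(Q/a)\to H^{i+1}(F/a)$ vanish for $i<n$. If a composite $F\to P\to P'$ is $n$-pure, so is $F\to P$.

\begin{lemma}\label{length}
For a finite filtration of $P$ by perfect complexes and $a\neq0$, we have $\ell H^i(P/a)\leq\sum_j\ell H^i(\gr^j/a)$. The filtration is $n$-pure if and only if equality holds for all $i<n$ and all $a\neq0$.
\end{lemma}

\begin{proof}
In a triangle $F\to P\to Q$, the difference $\ell H^i(F/a)+\ell H^i(Q/a)-\ell H^i(P/a)$ is the sum of the lengths of the images of the connecting maps leaving degrees $i-1$ and $i$. Applying this to successive steps of the filtration gives the inequality, and gives equality for an $n$-pure filtration. Conversely, equality for $P$ forces the difference to vanish for each triangle $\Fil^j\to P\to P/\Fil^j$.
\end{proof}

Over any ring $R$, the complexes $R[-i]$ and $[R\xrightarrow{a}R]$ (in degrees $i,i+1$) corepresent the functors $Y\mapsto H^i(Y)$ and $Y\mapsto H^i(Y/a)$. This proves the following.

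\begin{lemma}\label{yoneda}
Let $\gamma\colon Q\to F[1]$ be a map of $R$-complexes. If $\gamma$ induces zero on $H^i(Q)$, it vanishes on every summand $R[-i]$ of $Q$. If it induces zero on $H^i(Q/a)$, it vanishes on every summand $[R\xrightarrow{a}R]$ starting in degree $i$.\qed
\end{lemma}

\begin{proposition}\label{pure}
Let $F\to P$ be $n$-pure, with cone $Q$.
\begin{enumerate}
\item For $i\leq n$, the map $H^i(F)\to H^i(P)$ is a split injection and the sequence $0\to H^i(F)_{\tor}\to H^i(P)_{\tor}\to H^i(Q)_{\tor}\to0$ is split exact. For $i<n$, the map $H^i(P)\to H^i(Q)$ is onto.
\item For $i\leq n$, the space $H^i(F\otimes k)$ injects into $H^i(P\otimes k)$ and meets $B^i_m(P)$ in $B^i_m(F)$. For $i<n$, it meets $Z^i(P)$ in $Z^i(F)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $Q=Q_1\oplus Q_2$, where $Q_1$ collects the elementary summands starting in degrees $<n$. For $i<n$, every element in the image of $H^i(Q)\to H^{i+1}(F)$ is divisible by all $a\neq0$, hence is zero. By Lemma \ref{yoneda}, the map $Q\to F[1]$ vanishes on $Q_1$. So $P\simeq Q_1\oplus P_2$, with a triangle $F\to P_2\to Q_2$.

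Since $Q_2$ is a complex of free modules in degrees $\geq n$, the map $H^i(F)\to H^i(P_2)$ is bijective for $i<n$ and injective for $i=n$, and likewise after tensoring with $k$. The cokernel of $H^n(F)\to H^n(P_2)$ is finitely generated and embeds in the torsion-free module $H^n(Q_2)$, so it is free. In particular $H^n(F)_{\tor}=H^n(P_2)_{\tor}$. All the assertions follow.
\end{proof}

\begin{definition}
Let $R$ be a $p$-torsion-free $\Z_p$-algebra. A perfect $R$-complex $P$ is \emph{$n$-constant} if
\[
P\simeq(P_0\otimes_{\Z_p}R)\oplus P_1,
\]
where $P_0$ is a finite sum of elementary $\Z_p$-complexes starting in degrees $<n$, and $P_1$ is a bounded complex of finite free $R$-modules in degrees $\geq n$.
\end{definition}

\begin{lemma}\label{constant}
Let $P$ be $n$-constant and let $R\to V$ be a map of $\Z_p$-algebras.
\begin{enumerate}
\item We have $H^i((P\otimes V)/a)=H^i((P_0\otimes V)/a)$ for $i<n$ and $a\neq0$, and $H^i(P\otimes V)_{\tor}=H^i(P_0)_{\tor}\otimes V$ for $i\leq n$.
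\item Inside $H^i(P\otimes k)$ we have $Z^i(P\otimes V)=Z^i(P_0)\otimes k$ for $i<n$, and $B^i_m(P\otimes V)=B^i_m(P_0)\otimes k$ for $i\leq n$. In particular, these subspaces depend only on the map $R\to k$.
\end{enumerate}
\end{lemma}

\begin{proof}
The ring $V$ is flat over $\Z_p$. Neither $P_1\otimes V$ nor $(P_1\otimes V)/a$ has cohomology below degree $n$, and $H^n(P_1\otimes V)$ is torsion-free.
\end{proof}

\section{Consequences of the Frobenius on prismatic cohomology}

\subsection{Notations and Setup}
Since ramification is to play no role, we work over a complete algebraically closed extension $C$ of $\mathbb{Q}_p$, with ring of integers $\cO$ and residue field $k$. Let $A=A_{\inf}=W(\cO^\flat)$, with its bijective Frobenius $\phi$, and let $\xi$ generate the kernel of $\theta\colon A\to\cO$. The ring $A$ is local. We normalize the valuation $v$ of $\cO^\flat=A/p$ by $v(\xi)=1$; the isomorphism $\cO^\flat/\xi\cong\cO/p$ then respects valuations. The ring $A_{\crys}$ is $p$-torsion-free and $p$-adically complete, and $\phi(\xi)\in pA_{\crys}$. Its maps to $\cO$ and to $W(k)$ induce the same map to $k$.

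For an $A$-complex $P$ we put
\[
P_{\HT}=P\otimes_{A,\theta}\cO,\qquad P_{\dR}=P\otimes_{A,\theta\phi}\cO,\qquad P_{\crys}=P\otimes_{A,\phi}A_{\crys}.
\]

Until Subsection \ref{proofs}, $\cX$ is a smooth proper formal scheme over $\cO$, with special fiber $\cX_0$ of dimension $d$ and generic fiber $X$. Let $\Delta$ be its prismatic complex relative to $(A,(\xi))$, a commutative $A$-algebra in $D(\cX_{\et})$, and put $M=\RG(\cX,\Delta)$. We use the following results.

\begin{theorem}[Bhatt--Morrow--Scholze, Bhatt--Scholze]\label{prisms}
\leavevmode
\begin{enumerate}
\item The complex $M$ is perfect, each $H^i(M)[1/p]$ is free over $A[1/p]$, and $M\otimes W(C^\flat)\simeq\RG_{\et}(X,\Z_p)\otimes W(C^\flat)$ \cite[Theorem 14.3]{BMS}, \cite[Example 1.9(2)]{BS}.
\item The complex $\Delta/\xi$ is an $\cO_\cX$-algebra with cohomology algebra $\bigoplus\Omega^i_{\cX/\cO}$ \cite[Theorem 4.11]{BS}. If $\cX$ lifts to $A/\xi^2$, then $\tau^{\leq1}(\Delta/\xi)$ splits \cite[Remark 4.14, Proposition 4.15]{BS}, \cite[\S3.2]{ALB}.
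\item The linearized Frobenius $\phi^*\Delta\to\Delta$ is identified with the natural map $L\eta_\xi\Delta\to\Delta$ \cite[Theorem 15.3]{BS}.
\item There is a Frobenius-equivariant isomorphism $M_{\crys}\simeq\RG_{\crys}(\cX_{\cO/p}/A_{\crys})$, induced by an isomorphism of sheaves of algebras \cite[Theorem 5.2, Example 1.9(2)]{BS}.
\end{enumerate}
\end{theorem}

By crystalline base change, (4) specializes to identifications
\[
M_{\dR}=\RG_{\dR}(\cX/\cO),\qquad M_{\crys}\otimes W(k)=\RG_{\crys}(\cX_0/W(k)),
\]
which induce the same identification $M_{\crys}\otimes k=\RG_{\dR}(\cX_0/k)$. By (1), the \'etale, de Rham and crystalline cohomology groups have the same rank in each degree.

The complex $M_{\dR}$ carries the Hodge filtration $F^i=\RG(\cX,\Omega^{\geq i})$, and $M_{\HT}$ carries the conjugate filtration $\RG(\cX,\tau^{\leq i}(\Delta/\xi))$. Both have graded pieces $\RG(\cX,\Omega^i)[-i]$. The lifting hypothesis will enter only through the condition
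\begin{equation}\tag{HT}\label{HT}
\text{the conjugate filtration of $M_{\HT}$ is $p$-pure.}
\end{equation}

\begin{lemma}\label{lifting}
If $\cX$ lifts to $A/\xi^2$, then \eqref{HT} holds.
\end{lemma}

\begin{proof}
We argue as in \cite{DI,Li}. Choose a map $\Omega^1[-1]\to\Delta/\xi$ inducing the identity in degree one. For $i<p$, take its $i$-th tensor power, precompose with the antisymmetrization $\Omega^i\to(\Omega^1)^{\otimes i}$ (which involves $1/i!$), and multiply. This gives $\bigoplus_{i<p}\Omega^i[-i]\simeq\tau^{\leq p-1}(\Delta/\xi)$. It therefore suffices to check that $\RG(\tau^{\leq j}(\Delta/\xi))\to M_{\HT}$ is $p$-pure for $j\geq p-1$. The sheaves $\Omega^i$ are flat over $\cO$, so the cone of this map lies in degrees $\geq p$ modulo any $a\neq0$.
\end{proof}

\subsection{Frobenius Complexes}

\begin{definition}
A \emph{Frobenius complex} is a perfect $A$-complex $P$ with $P\otimes k\in D^{\geq0}$, together with a map $\Phi\colon\phi^*P\to P$ such that $H^i(\cone(\Phi)/p^m)$ is killed by $\xi^i$ for all $i\geq0$ and $m\geq1$. We write $\phi$ also for the associated semilinear endomorphism. We call $P$ \emph{nilpotent} if $\phi$ is nilpotent on $H^*(P\otimes k)$.
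\end{definition}

For a Frobenius complex, $\xi^i$ kills the cokernel of $\Phi$ on $H^i(-/p^m)$ and the kernel of $\Phi$ on $H^{i+1}(-/p^m)$. The gain of one degree in the second statement is the phenomenon exploited in \cite{LL}.

\begin{lemma}\label{height}
The complex $M$ is a Frobenius complex.
\end{lemma}

\begin{proof}
By Theorem \ref{prisms}(2), $M\otimes k\in D^{\geq 0}$. By the same statement and derived completeness, $\Delta$ has cohomology sheaves in degrees $[0,d]$, and the zeroth one is $\xi$-torsion-free. Truncating a flat resolution, we represent $\Delta$ by a complex $\cK$ of $\xi$-torsion-free sheaves in degrees $[0,d]$. Then $L\eta_\xi\Delta$ is the subcomplex $\eta\cK\subset\cK$ with terms $\{x\in\xi^i\cK^i: dx\in\xi^{i+1}\cK^{i+1}\}$. Hence $\cone(\Phi)=\RG(\cX,\mathcal{Q})$, where $\mathcal{Q}=\cK/\eta\cK$.

We have $\xi^d\mathcal{Q}=0$. Dividing by $\xi^j$ identifies $\xi^j\mathcal{Q}/\xi^{j+1}\mathcal{Q}$ with the quotient of $\cK/\xi$ by its subcomplex $\tau^{\leq j}(\cK/\xi)$. Its cohomology sheaves are $p$-torsion-free and lie in degrees $>j$. Consequently $\RG(\cX,\xi^i\mathcal{Q})/p^m$ lies in degrees $>i$. Multiplication by $\xi^i$ on $\cone(\Phi)/p^m$ factors through this complex.
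\end{proof}

Let $U=\RG_{\et}(\cX_0,\Z_p)$, a perfect $\Z_p$-complex, and let Frobenius act on it as the identity. Since $\cX$ and $\cX_0$ have the same \'etale site, the unit maps $\Z/p^m\to\Delta/p^m$ give a Frobenius-equivariant map $U\otimes A\to M$. We define $M'$ by the triangle
\begin{equation}\label{triangle}
U\otimes A\longrightarrow M\longrightarrow M'.
\end{equation}

\begin{lemma}\label{reduced}
The complex $M'$ is a nilpotent Frobenius complex.
\end{lemma}

\begin{proof}
As $\Phi$ is an isomorphism on $U\otimes A$, its cones on $M$ and on $M'$ agree. Up to a Frobenius twist, $M\otimes k$ is $\RG_{\dR}(\cX_0/k)$. Consider
\[
H^i_{\et}(\cX_0,\F_p)\otimes k\longrightarrow H^i_{\dR}(\cX_0/k)\longrightarrow H^i(\cX_0,\cO_{\cX_0}).
\]
A finite-dimensional $k$-vector space with a Frobenius-semilinear endomorphism is functorially the sum of a bijective part and a nilpotent part. The second map is an isomorphism on bijective parts, because Frobenius is zero on $\Omega^{\geq1}$. The composite is an isomorphism onto the bijective part, by Artin--Schreier theory. So the first map is injective, and Frobenius is nilpotent on its cokernel. Thus $M'\otimes k\in D^{\geq0}$, and $\phi$ is nilpotent on its cohomology.
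\end{proof}

\begin{lemma}\label{nilpotent}
Let $P$ be a nilpotent Frobenius complex and let $m,N\geq1$. For $s\gg0$, the operator $\phi^s$ maps $H^*(P/p^m)$ into $\xi^NH^*(P/p^m)$ and kills $H^*(P\otimes W(k)/p^m)$.
\end{lemma}

\begin{proof}
Represent $P$ by a minimal complex of finite free modules, and $\phi$ by a chain map. Some power $\phi^t$ has matrix entries in the maximal ideal of $A$. These finitely many entries lie in $J=(p,[\varpi])$ for some non-unit $\varpi\in\cO^\flat$. Since $\phi(J)\subset J$, we get $\phi^{tr}(P)\subset J^rP$ for all $r$. Hence $\phi^s(P)\subset(p^m,\xi^N)P$ for $s\gg0$. The first claim follows because $\xi$ is a nonzerodivisor in $A/p^m$. The second follows on taking $N\geq m$, because $\xi$ maps into $pW(k)$.
\end{proof}

The next proposition takes the place of the bound on ramification.

\begin{proposition}\label{key}
Let $P$ be a Frobenius complex such that
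\begin{equation}\label{inequality}
\ell H^i(P_{\dR}/p^m)\leq\ell H^i(P_{\HT}/p^m)\qquad\text{for all } i<p,\ m\geq1.
\end{equation}
Then $P$ is $(p-1)$-constant. If $P$ is nilpotent, it is $p$-constant.
\end{proposition}

\begin{proof}
A minimal model shows that $P$ is $0$-constant. Suppose that $P=(P_0\otimes A)\oplus P_1$ is $i$-constant, where either $i\leq p-2$, or $i=p-1$ and $P$ is nilpotent. Let $D\colon P_1^i\to P_1^{i+1}$ be the differential. It suffices to find bases in which $D$ is a rectangular diagonal matrix whose nonzero entries are powers of $p$. Indeed, $Dx=p^ay$ forces $y$ to be a cocycle. So the elementary complexes starting in degree $i$ split off from $P_1$, and $P$ is $(i+1)$-constant.

We claim that for every $m\geq0$ there are bases in which
\[
D=D_m\oplus p^mD',
\]
with $D_m$ a square diagonal matrix whose diagonal entries are of the form $p^a$, $a<m$. For $m=0$ there is nothing to prove. Assume the claim for $m$. Invertible matrices over $\cO^\flat$ lift to invertible matrices over $A$, so we may suppose that
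\[
D'\equiv\mathrm{diag}(1,\dots,1,t_1,\dots,t_r,0,\dots,0)\pmod p,
\]
where $t_j\in\cO^\flat$ has valuation $0<b_j<\infty$. We show that $r=0$. Suppose not.

\emph{A lower bound.} We compare the two sides of \eqref{inequality} in degree $i$, modulo $p^{m+1}$. The summand $P_0\otimes A$ contributes equally to both. The summand $P_1$ contributes the kernel of the specialization of $D$, and the block $D_m$ again contributes equally. For the block $p^mD'$ only $D'$ modulo $p$ matters, and $\theta$ and $\theta\phi$ send $t_j$ to $t_j$ and $t_j^p$ in $\cO/p=\cO^\flat/\xi$. Therefore
\[
0\geq\ell H^i(P_{\dR}/p^{m+1})-\ell H^i(P_{\HT}/p^{m+1})=\sum_{j=1}^r\bigl(\min(pb_j,1)-\min(b_j,1)\bigr).
\]
Each term is nonnegative, and is positive if $b_j<1$. So $b_j\geq1$ for all $j$.

\emph{An upper bound.} Let $T$ be the $\xi$-power torsion submodule of $H^{i+1}(P/p^{m+1})$. The modules $A/p^a$ have no $\xi$-torsion. Hence $P_0\otimes A$ does not contribute to $T$, and $T$ is also the $\xi$-power torsion of the cokernel of $D$ modulo $p^{m+1}$. The block $D_m$ does not contribute either. The cokernel of $p^mD'$ modulo $p^{m+1}$ contains the cokernel of $D'$ modulo $p$, with quotient free over $A/p^m$. We conclude that
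\[
T\simeq\bigoplus_{j=1}^r\cO^\flat/t_j,\qquad\phi^*T\simeq\bigoplus_{j=1}^r\cO^\flat/t_j^p.
\]
As $\phi^*T$ is killed by a power of $\xi$, the map $\Phi$ sends it into $T$. The kernel of $\phi^*T\to T$ is killed by $\xi^i$, so it has length at most $ri$. Thus
\[
\ell(T)\geq\ell\bigl(\Phi(\phi^*T)\bigr)\geq p\sum b_j-ri\geq\ell(T)+r(p-1-i).
\]
This is absurd if $i\leq p-2$. If $i=p-1$, it says that $\phi\colon T\to T$ is surjective. But then $P$ is nilpotent, and Lemma \ref{nilpotent} gives
\[
\phi^s(T)\subset T\cap\xi^NH^{i+1}(P/p^{m+1})=\xi^NT=0
\]
for suitable $N$ and $s$. Again we have a contradiction.

So $r=0$. Row and column operations now bring $D'$ to the form $\mathrm{id}\oplus pD''$, which proves the claim for $m+1$. In this process the block $D_m$ is only ever enlarged, so it stabilizes. From then on the complementary block changes only by changes of bases. It is therefore divisible by every power of $p$, and so is zero.
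\end{proof}

\subsection{The Hodge Filtration}

\begin{theorem}\label{hodge}
Assume \eqref{HT}. Then $M$ is $(p-1)$-constant and $M'$ is $p$-constant. For $j\geq1$, the maps $F^j\to M'_{\dR}$ and $F^j\to M_{\dR}$ are $p$-pure.
\end{theorem}

\begin{proof}
The two filtrations on the specializations of $M$ have the same graded pieces. So Lemma \ref{length} and \eqref{HT} give \eqref{inequality} for $M$. By Lemma \ref{height} and Proposition \ref{key}, $M$ is $(p-1)$-constant.

Let $\iota\colon U\otimes\cO\to\RG(\cX,\cO_\cX)$ be induced by the unit maps $\Z/p^m\to\cO_\cX/p^m$. The maps $\cO_\cX\to\Delta/\xi$ and $\Omega^\bullet\to\cO_\cX$ are unital. Hence $U\otimes\cO\to M_{\HT}$ factors through $\iota$, and the composite $U\otimes\cO\to M_{\dR}\to\RG(\cX,\cO_\cX)$ equals $\iota$.

Filter $M'_{\HT}$ by the cones of the maps $U\otimes\cO\to\RG(\cX,\tau^{\leq j}(\Delta/\xi))$, for $j\geq0$. Filter $M'_{\dR}$ by $\Fil^0=M'_{\dR}$ and $\Fil^j=F^j$ for $j\geq1$. In both cases the graded pieces are $\gr^0=\cone(\iota)$ and $\gr^j=\RG(\cX,\Omega^j)[-j]$ for $j\geq1$. The connecting maps of the first filtration factor through those of the conjugate filtration of $M_{\HT}$, so the first filtration is $p$-pure. By Lemma \ref{length}, for $i<p$ and $a\neq0$,
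\begin{equation}\label{sandwich}
\ell H^i(M'_{\dR}/a)\leq\sum_j\ell H^i(\gr^j/a)=\ell H^i(M'_{\HT}/a).
\end{equation}
Lemma \ref{reduced} and Proposition \ref{key} now show that $M'$ is $p$-constant. By Lemma \ref{constant}(1), the outer terms of \eqref{sandwich} are then equal. So the filtration of $M'_{\dR}$ is $p$-pure. Finally, $F^j\to M'_{\dR}$ factors through $M_{\dR}$, so $F^j\to M_{\dR}$ is $p$-pure too.
\end{proof}

\subsection{Virtual Hodge Numbers}
When $e\leq p-1$, the de Rham cohomology of a lift is the base change of the crystalline cohomology of the special fiber, and this is how \cite{Li} passes to virtual Hodge numbers. In general no such identification is available. The following is our substitute.

\begin{proposition}\label{crys}
Assume \eqref{HT}. Then $M_{\crys}$ is $p$-constant over $A_{\crys}$.
\end{proposition}

\begin{proof}
Write $M'=(P_0\otimes A)\oplus P_1$ as in the definition of $p$-constancy. Fix $0\leq i<p$ and $m\geq1$, and consider the connecting map of \eqref{triangle}:
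\[
\partial\colon H^i(M'/p^m)=H^i(P_0/p^m)\otimes A\longrightarrow H^{i+1}(U/p^m)\otimes A.
\]
Its formation commutes with base change to any $p$-torsion-free $A$-algebra. We first show that it becomes zero along $\phi\colon A\to A_{\crys}$. The finite group $H^{i+1}(U/p^m)$ embeds in a free $\Z/p^m$-module. So it is enough to treat $\lambda\circ\partial$, for a homomorphism $\lambda\colon H^{i+1}(U/p^m)\to\Z/p^m$. The image of $\lambda\circ\partial$ is a finitely generated ideal $I\subset A/p^m$, with three properties.

(a) \emph{We have $\xi^iI\subset\phi(I)$.} Indeed, $\lambda\circ\partial$ commutes with $\phi$, and $\xi^i$ kills the cokernel of $\phi$ on $H^i(M'/p^m)$.

(b) \emph{The ideal $I$ maps to zero in $W(k)/p^m$.} Indeed, after base change to $W(k)$, Frobenius is nilpotent on the source of $\partial$ by Lemma \ref{nilpotent}, and bijective on the target.

(c) \emph{We have $\theta(I)=\theta\phi(I)$ in $\cO/p^m$.} The images of the two specializations of $\partial$ are the kernels of the maps from $H^{i+1}(U/p^m)\otimes\cO$ to $H^{i+1}(M_{\HT}/p^m)$ and to $H^{i+1}(M_{\dR}/p^m)$. We check that both equal the kernel $N$ of the map to $H^{i+1}(\cX,\cO_\cX/p^m)$ induced by $\iota$. For the first, this follows from \eqref{HT}. The second is contained in $N$. Conversely, the image of an element of $N$ in $H^{i+1}(M_{\dR}/p^m)$ comes from some $w\in H^{i+1}(F^1/p^m)$. This $w$ dies in $H^{i+1}(M'_{\dR}/p^m)$, so $w=0$ by Theorem \ref{hodge}.

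Suppose $I\neq0$. Write $I=p^{m-n}J$, where $1\leq n\leq m$ and $J\subset A/p^n$ is nonzero modulo $p$. Properties (a)--(c) hold for $J$, with $n$ in place of $m$. Let $b$ be the valuation of a generator of the image of $J$ in $\cO^\flat$. By (a), $pb\leq i+b$, so $b\leq1$. By (b), each element of $J$ is represented by a sum $\sum_{s<n}p^s[c_s]$ with all $v(c_s)>0$. Moreover $v(c_0)\geq b>0$. Under $\theta\phi$ every such sum has valuation $>b$. Under $\theta$, a sum with $v(c_0)=b$ has valuation exactly $b$. This contradicts (c) unless $n\leq b$. So $n=b=1$, which means that $I$ is generated by $p^{m-1}\xi$. Since $\phi(\xi)\in pA_{\crys}$, the ideal $\phi(I)$ vanishes in $A_{\crys}/p^m$, as wanted.

The modules $H^{i+1}(U)\otimes A_{\crys}$ are $p$-adically separated, so the connecting map also vanishes on $H^i(M'_{\crys})$ for $i<p$. By Lemma \ref{yoneda}, the map $M'_{\crys}\to U\otimes A_{\crys}[1]$ is zero on $P_0\otimes A_{\crys}$. Write $U=U_0\oplus U_1$, where $U_0$ collects the elementary summands starting in degrees $<p$. Every map $(P_1)_{\crys}\to U_0\otimes A_{\crys}[1]$ is zero, because the source consists of free modules in degrees $\geq p$ and the target lies in degrees $\leq p-1$. Hence $M_{\crys}$ is the direct sum of $(P_0\oplus U_0)\otimes A_{\crys}$ and an extension of $(P_1)_{\crys}$ by $U_1\otimes A_{\crys}$. This extension is a complex of finite free modules in degrees $\geq p$.
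\end{proof}

Let $B^n_m\subset Z^n\subset H^n_{\dR}(\cX_0/k)$ be the subspaces attached to the $W(k)$-complex $\RG_{\crys}(\cX_0/W(k))$. They depend only on $\cX_0$. We give their quotients the filtrations induced by the Hodge filtration $\Fil^\bullet$ of $H^n_{\dR}(\cX_0/k)$. By definition,
\[
\mathfrak{h}^{i,j}(\cX_0)=\dim\gr^i(Z^{i+j}/B^{i+j}_\infty).
\]
For $m\geq1$ we similarly put $\mathfrak{t}^{i,j}_m(\cX_0)=\dim\gr^i(B^{i+j}_m/B^{i+j}_{m-1})$.

\begin{corollary}\label{numbers}
Assume \eqref{HT}.
\begin{enumerate}
\item We have $Z^n(M_{\dR})=Z^n$ for $n<p$, and $B^n_m(M_{\dR})=B^n_m$ for $n\leq p$.
\item For $n\leq p$, the modules $H^n_{\dR}(\cX/\cO)$ and $H^n_{\crys}(\cX_0/W(k))$ are base changes of the same finitely generated $\Z_p$-module. For $n<p$, this module is $H^n_{\et}(X,\Z_p)$.
\item We have $\mathfrak{h}^{i,j}(\cX_0)=h^{i,j}(X)$ for $i+j<p$, and
\[
H^j(\cX,\Omega^i)_{\tor}\simeq\bigoplus_{m\geq1}(\cO/p^m)^{\mathfrak{t}^{i,j}_m(\cX_0)}\qquad\text{for } i+j\leq p.
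\]
\end{enumerate}
\end{corollary}

\begin{proof}
Apply Lemma \ref{constant} to the $p$-constant complex $M_{\crys}$ and the maps from $A_{\crys}$ to $\cO$ and to $W(k)$. Since the ranks agree, this gives (1) and the first half of (2). For the second half, apply it to the $(p-1)$-constant complex $M$ and the maps $\theta\phi\colon A\to\cO$ and $A\to W(C^\flat)$.

The Hodge filtration is $p$-pure, and $F^i\otimes k=\RG(\cX_0,\Omega^{\geq i})$. So (1) and Proposition \ref{pure}(2) give, for $n<p$,
\begin{equation}\label{rank}
\rank H^n(F^i)=\dim(\Fil^i\cap Z^n)-\dim(\Fil^i\cap B^n_\infty)=\dim\Fil^i(Z^n/B^n_\infty).
\end{equation}
For $n\leq p$, the module $H^n(F^i)_{\tor}$ is a direct summand of $H^n_{\dR}(\cX/\cO)_{\tor}$. By (2) and the uniqueness of elementary divisors, it is a sum of modules $\cO/p^m$ with $m$ an integer. The computation \eqref{rank}, made with $B^n_m$ and $B^n_{m-1}$, shows that $\cO/p^m$ occurs $\dim\Fil^i(B^n_m/B^n_{m-1})$ times. Now (3) follows from Proposition \ref{pure}(1), applied to the $p$-pure maps $F^{i+1}\to F^i$.
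\end{proof}

\subsection{Main Theorem}\label{proofs}

\begin{proof}[Proof of Theorem \ref{truncated}]
Let $C$ be the completed algebraic closure of $K$. The map $\mathfrak{S}\to A$ given by $u\mapsto[\pi^\flat]$ lifts $\cO_K\to\cO$ and sends $E$ into $(\xi)$. So $\cX_\cO$ lifts to $A/\xi^2$, and satisfies \eqref{HT} by Lemma \ref{lifting}. By Theorem \ref{hodge} and faithful flatness of $\cO_K\to\cO$, the Hodge filtration of $\RG_{\dR}(\cX/\cO_K)$ is $p$-pure. With Proposition \ref{pure}, this gives (1).

The numbers $\mathfrak{h}^{i,j}$ and $\mathfrak{t}^{i,j}_m$ are unchanged by an extension of the perfect ground field. A finitely generated $\cO_K$-module is determined up to isomorphism by its base change to $\cO$. So (2) and (3) follow from Corollary \ref{numbers}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
As above, we may work over $\cO$ and assume \eqref{HT}. We may also assume that $\cX$ is connected, of relative dimension $d\leq p$. Serre duality identifies $\RG(\cX,\Omega^i)^\vee[-d]$ with $\RG(\cX,\Omega^{d-i})$. Poincar\'e duality identifies $P^\vee[-2d]$ with $P$, for $P=\RG_{\dR}(\cX/\cO)$ and for $P=\RG_{\crys}(\cX_0/W(k))$. Both Poincar\'e pairings reduce to the cup product on $H^*_{\dR}(\cX_0/k)$.

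By Theorem \ref{hodge} and Lemma \ref{length}, the equality
\[
\ell H^n(M_{\dR}/a)=\sum_{i+j=n}\ell H^j(\cX,\Omega^i/a)
\]
holds for $n<d$ and all $a\neq0$. By duality and \eqref{duality}, it holds for $n>d$. The two sides have the same alternating sum over $n$, so it holds for $n=d$ as well. Hence the Hodge filtration is $n$-pure for every $n$, and Proposition \ref{pure} gives split degeneration.

By Corollary \ref{numbers}(1), $Z^n(M_{\dR})=Z^n$ for $n<d$, and $B^n_\infty(M_{\dR})=B^n_\infty$ for $n\leq d$. In both theories $Z^n$ is the orthogonal complement of $B^{2d-n}_\infty$ under the cup product, by \eqref{duality}. So both equalities hold for all $n$. Therefore \eqref{rank} holds for all $n$, and $\mathfrak{h}^{i,j}(\cX_0)=h^{i,j}(X)$ for all $i,j$.

It remains to determine the torsion. In total degrees $\leq p$, this is Corollary \ref{numbers}(2),(3). By duality and \eqref{duality}, the de Rham and crystalline torsion in degree $n>p$ is isomorphic to that in degree $2d+1-n\leq p$. Likewise $H^j(\cX,\Omega^i)_{\tor}\simeq H^{d+1-j}(\cX,\Omega^{d-i})_{\tor}$.
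\end{proof}

\subsection{Summary}
For any $K$ and in any dimension, we have the implications
\[
\begin{gathered}
\text{$\cX$ lifts to $\mathfrak{S}/(E^2)$}\ \Longrightarrow\ \text{$\cX_\cO$ lifts to $A/\xi^2$}\ \Longrightarrow\ \text{\eqref{HT}}\\
\Longrightarrow\ \text{the conclusions of Theorem \ref{truncated}}.
\end{gathered}
\]
In dimension at most $p$, condition \eqref{HT} implies the conclusions of Theorem \ref{main}. By the universal coefficient sequence, \eqref{HT} also holds whenever the Hodge--Tate spectral sequence is split degenerate. So in dimension at most $p$, split degeneration of the Hodge--Tate spectral sequence implies that of the Hodge--de Rham spectral sequence, with no hypothesis on lifting or ramification.

\section{An example in dimension $p+1$}

We now prove Theorem \ref{example}. We start from a group acting on a real torus, pass to a quotient stack of an abelian scheme, and approximate that stack by a projective scheme.

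\subsection{A topological example}
Nonzero differentials in the Hochschild--Serre spectral sequence of a semidirect product are a known phenomenon; see Totaro \cite{To} and Langer--L\"uck \cite{LaL}. We need one in a specific position, and give a direct construction.

\begin{proposition}\label{torus}
There are a finite $p$-group $G$ and a lattice $\Lambda$ with $G$-action such that, for $T=\Lambda\otimes\mathbb{R}/\Z$, some class $\omega\in H^p(T,\Z_p)^G$ does not lift to the equivariant cohomology group $H^p_G(T,\Z_p)$.
\end{proposition}

\begin{proof}
We identify $H^p(T,\Z_p)$ with the alternating $\Z_p$-valued $p$-linear forms on $\Lambda$.

\emph{The case $p>2$.} Let $\zeta$ be a primitive $p$-th root of unity, and let $e_1,\dots,e_p$ be the standard basis of $\mathbb{Q}(\zeta)^p$. Put
\[
w=\frac{e_1+\dots+e_p}{\zeta-1},\qquad\Lambda=\Z[\zeta]^p+\Z[\zeta]w,\qquad\omega=\mathrm{Tr}_{\mathbb{Q}(\zeta)/\mathbb{Q}}\circ\det.
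\]
Let $G=H\times\langle\sigma\rangle$, where $H=\Z/p$ permutes the $e_i$ cyclically and $\sigma$ is multiplication by $\zeta$. Both act with determinant $1$. On $\Lambda$ the determinant takes values in $\Z[\zeta]+\Z(\zeta-1)^{-1}$, and $(\zeta-1)^{-1}$ has trace $(1-p)/2$. So $\omega$ is integral and $G$-invariant.

Suppose that $\omega$ has a lift $\widetilde\omega$. Each $z\in\Lambda^H$ defines a loop $S^1\to T$ fixed pointwise by $H$. Pulling back $\widetilde\omega$ gives a class
\[
r(z)\in H^p(S^1\times BH,\Z_p)=H^{p-1}(BH,\Z_p)\simeq\F_p.
\]
The function $r$ is additive, by the K\"unneth formula for $(\Lambda^H\otimes\mathbb{R}/\Z)\times BH$. It is $\sigma$-invariant, since $\widetilde\omega$ is $G$-equivariant. Hence $r(e_1+\dots+e_p)=r(\sigma w-w)=0$.

We compute the same class in another way. The $e_i$ define an $H$-equivariant map $T_1=(\mathbb{R}/\Z)^p\to T$. The complement $T_2$ of the open cell $(0,1)^p\subset T_1$ has dimension $p-1$, and $H$ acts freely on $T_2\setminus\{0\}$. Since $H^p(BH,\Z_p)=0$, we get $H^p_H(T_2,\Z_p)=0$. So the pullback of $\widetilde\omega$ to $T_1$ comes from $H^p_H(T_1,T_2;\Z_p)$, which is generated by the Thom class of the regular representation $\mathbb{R}^p$. Its coefficient is $\omega(e_1,\dots,e_p)=p-1$, a unit. Restricting to the diagonal circle, we find that $r(e_1+\dots+e_p)$ is a unit multiple of the Euler class of $\mathbb{R}^p/\mathbb{R}$. This representation is a sum of $(p-1)/2$ nontrivial complex characters, so its Euler class is nonzero. This is a contradiction.

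\emph{The case $p=2$.} Let $\Lambda$ be the Hurwitz order in the quaternions, spanned by $1,\mathbf{i},\mathbf{j},\mathbf{k}$ and $w=(1+\mathbf{i}+\mathbf{j}+\mathbf{k})/2$. Let $G=\{\pm1,\pm\mathbf{i},\pm\mathbf{j},\pm\mathbf{k}\}$ act by left multiplication. Put $\omega(a,b)=\langle a(\mathbf{i}+\mathbf{k}),b\rangle$, using the Euclidean inner product. This form is alternating, and invariant under left multiplication by quaternions of norm one. It is integral on $\Lambda$, because $a(\mathbf{i}+\mathbf{k})$ has even norm and therefore has integer coordinates with even sum.

A lift of $\omega$ to $H^2_G(T,\Z_2)=H^2(\Lambda\rtimes G,\Z_2)$ gives a central extension of $\Lambda\rtimes G$ by $\Z_2$ whose commutator pairing on $\Lambda$ is $\pm\omega$. Choose lifts $\tau$ of $-1\in G$ and $\tilde a$ of $a\in\Lambda$. The element $(\tilde a\tau)^2$ lies in $\Z_2$, and its class modulo $2$ depends only on the conjugacy class of $(a,-1)$. So
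\[
q(a)=(\tilde a\tau)^2\tau^{-2}=\tilde a\tau\tilde a\tau^{-1}\bmod2
\]
is a $G$-invariant function on $\Lambda/2\Lambda$. Taking $\tilde a\tilde b$ as the lift of $a+b$ gives $q(a+b)=q(a)+q(b)+\omega(a,b)$. Now $\mathbf{k}w=w\mathbf{j}$ and $w+\mathbf{k}w=\mathbf{j}+\mathbf{k}$. Hence
\[
q(1+\mathbf{i})=\omega(1,\mathbf{i})=1,\qquad q(\mathbf{j}+\mathbf{k})=\omega(w,w\mathbf{j})=\omega(1,\mathbf{j})=0.
\]
But $1+\mathbf{i}\equiv\mathbf{j}+\mathbf{k}$ modulo $2\Lambda$, a contradiction.
\end{proof}

\subsection{A stacky example}

\begin{notation}
Let $k=\overline{\F}_p$ and $W=W(k)$, and let $C$ be the completed algebraic closure of $W[1/p]$. Choose an imaginary quadratic field $F$ in which $p$ is inert. Let $\cE/W$ be an elliptic curve with an action of $\cO_F$, namely the canonical lift of a supersingular curve with such an action \cite{Gr}. Fix $\alpha\in\cO_F$ generating $(\cO_F/p)^\times$. It acts on $H^1(\cE,\cO_\cE)$ by a scalar $a\in W$, and on $H^0(\cE,\Omega^1)$ by the conjugate $\bar a=\phi(a)$. Modulo $p$, the element $a$ has order $p^2-1$ and $\bar a\equiv a^p$.

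With $G,\Lambda,\omega$ as in Proposition \ref{torus}, put $\cA=\cE\otimes_{\Z}\Lambda$ and $L=\mathrm{Hom}(\Lambda,\Z_p)$. The actions of $G$ and $\cO_F$ on the abelian scheme $\cA$ commute. By the cohomology of $[\cA/G]$ in a given theory we mean that of $\RG(G,\RG(\cA))$.
\end{notation}

The following is an instance of the discrepancy between coherent and de Rham cohomology found by Petrov \cite{Pe}. Our proof transports Proposition \ref{torus} through $A_{\inf}$-cohomology.

\begin{proposition}\label{stack}
The map $H^p_{\dR}([\cA/G]/W)\to H^p([\cA/G],\cO_{[\cA/G]})$ is not surjective.
\end{proposition}

\begin{proof}
We use coherent cohomology of the structure sheaf, de Rham cohomology, $p$-adic \'etale cohomology of the fiber over $C$, and $A_{\inf}$-cohomology, which is $\phi^*M$ in the notation of Section 3. The last one specializes to de Rham cohomology along $A\to W$, by Theorem \ref{prisms}(4). In each theory $H^1(\cE)$ is free and $H^j(\cA)=\bigwedge^j(L\otimes H^1(\cE))$. For $A_{\inf}$-cohomology this follows from the de Rham case: the generic ranks equal the dimensions over $k$, so a minimal model has zero differentials. Thus there are spectral sequences
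\[
E_2^{i,j}=H^i\Bigl(G,\bigwedge\nolimits^j(L\otimes H^1(\cE))\Bigr)\Longrightarrow H^{i+j}([\cA/G]),
\]
compatible with the endomorphisms coming from $\cO_F$ and with the comparison maps.

\emph{Step 1: eigenvalues.} We use Lieberman's trick of separating the rows by endomorphisms. In coherent cohomology, $\alpha$ acts on row $j$ by $a^j$, and $a^p-a^j$ is a unit for $0\leq j<p$. So every class in $H^p(\cA,\cO_\cA)^G$ lifts to $[\cA/G]$.

In the other three theories, multiplication by an integer $n$ acts on row $j$ by $n^j$. Taking for $n$ a primitive root modulo $p$ shows that $d_r=0$ for $2\leq r<p$. Differentials into row $0$ vanish because $G$ fixes the origin. So a class in $H^p(\cA)^G$ lifts to $[\cA/G]$ exactly when it is killed by
\[
\delta=d_p\colon H^p(\cA)^G\longrightarrow H^p(G,L)\otimes H^1(\cE).
\]

In $A_{\inf}$-cohomology, write $H^1(\cE)=Ax\oplus Ay$, where $\alpha x=ax$ and $\alpha y=\bar ay$. Then $H^p(\cA)$ is the direct sum of the modules
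\[
N_m=\bigwedge\nolimits^m(L\otimes Ax)\otimes\bigwedge\nolimits^{p-m}(L\otimes Ay),\qquad 0\leq m\leq p.
\]
On $N_m$, the endomorphism $\alpha$ acts by $a^m\bar a^{p-m}\equiv a^{1-m(p-1)}$ modulo $p$. This is congruent to $a$ only for $m=0$, and to $\bar a$ only for $m=p$. So on $N_m^G$ the $x$-component of $\delta$ vanishes unless $m=0$, and the $y$-component vanishes unless $m=p$. The same argument applies in de Rham cohomology.

For $z\in H^1(\cE)$, let $\omega[z]\in H^p(\cA)^G$ be the image of $\omega\in\bigwedge^pL$ under the map induced by $l\mapsto l\otimes z$. We obtain $f,g\in H^p(G,L)\otimes A$ such that
\[
\delta(\omega[sx+ty])=s^pfy+t^pgx
\]
for all scalars $s,t$, also after extension of scalars to $W(C^\flat)$.

\emph{Step 2: $f$ and $g$ are not both zero.} Choose an isomorphism $C\simeq\mathbb{C}$. Then $\cE(\mathbb{C})\simeq(\mathbb{R}/\Z)^2$ and $\cA(\mathbb{C})\simeq T\times T$. If $z\in H^1_{\et}(\cE_C,\Z_p)$ is the class of the first coordinate, then $\omega[z]$ restricts to $\omega$ on $T\times\{0\}$. So $\omega[z]$ does not lift, and $\delta(\omega[z])\neq0$. This persists after the faithfully flat extension $\Z_p\to W(C^\flat)$. There, by Theorem \ref{prisms}(1), $z$ has the form $sx+ty$.

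\emph{Step 3: $f$ has nonzero image in $H^p(G,L)\otimes W$.} Frobenius commutes with $\alpha$ and exchanges $a$ and $\bar a$. So $\phi(x)=c'y$ and $\phi(y)=cx$ for some $c,c'\in A$. On $H^1_{\dR}(\cE_0/k)$, Frobenius is nonzero and kills the image of $y$, which spans $H^0(\cE_0,\Omega^1)$. Hence $c'$ is a unit, and we rescale $y$ so that $c'=1$. The linearized Frobenius becomes invertible after inverting $\phi(\xi)$, so $c\neq0$ in $\cO^\flat$.

We have $\phi(\omega[x])=\omega[y]$ and $\phi(\omega[y])=c^p\omega[x]$. Since $\delta$ commutes with $\phi$, we get $g=c\,\phi(f)$ and $c^pf=\phi(g)$. By Step 2, $f\neq0$, and
\[
c^pf=\phi(c)\,\phi^2(f).
\]
Choose a composition series of the finite $p$-group $H^p(G,L)$. Let $S$ be its smallest member with $f\in S\otimes A$, and let $S'$ be the preceding member. The image $\bar f$ of $f$ in $(S/S')\otimes A=\cO^\flat$ is nonzero and satisfies $c^p\bar f=c^p\bar f^{p^2}$. So $\bar f$ is a root of unity, and its image in $k$ is nonzero. As $W$ is flat over $\Z_p$, this proves the claim.

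\emph{Step 4: conclusion.} We now work in de Rham cohomology. By Step 1, the image of $\omega[x]$ in $H^p(\cA,\cO_\cA)^G$ lifts to a class $\beta$ on $[\cA/G]$. Suppose that $\beta$ comes from $H^p_{\dR}([\cA/G]/W)$. The kernel of $H^p_{\dR}(\cA/W)\to H^p(\cA,\cO_\cA)$ is $\bigoplus_{m<p}N_m\otimes W$. So $\delta$ kills a class $\omega[x]+\nu$, with $\nu$ a $G$-invariant element of this kernel. By Step 1, the $y$-component of $\delta(\omega[x]+\nu)$ is the image of $f$. This contradicts Step 3.
\end{proof}

\subsection{Approximating $[\cA/G]$}
We use the Godeaux--Serre method \cite{Se}, much as in \cite{ABM}. Call a morphism $\cY'\to\cY$ of smooth projective $W$-schemes \emph{good} if, for every $i$, the cone of
\[
\RG(\cY_0,\Omega^i)[-i]\longrightarrow\RG(\cY'_0,\Omega^i)[-i]
\]
lies in degrees $\geq p+1$. The corresponding cones over $W$ are then complexes of free modules in degrees $\geq p+1$. So a good morphism induces isomorphisms on coherent and de Rham cohomology in degree $p$. If it is $G$-equivariant, the same is true for the quotient stacks.

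\begin{lemma}\label{lefschetz}
Let $\cY$ be smooth and projective over $W$, of pure relative dimension $n\geq p+2$. Then $\cY$ has a smooth hypersurface section $\mathcal{D}$ such that $\mathcal{D}\to\cY$ is good.
\end{lemma}

\begin{proof}
By Bertini's theorem, Serre vanishing and Serre duality, there is a smooth hypersurface section $D\subset\cY_0$ such that $H^j(\cY_0,\Omega^i(-mD))=0$ for all $i$, all $j<n$ and all $m\geq1$. Lifting its equation gives $\mathcal{D}$. We have $H^j(D,\Omega^i_{\cY_0}|_D(-mD))=0$ for $j<n-1$ and $m\geq1$. Induction on $i$, using the sequences
\[
0\to\Omega^{i-1}_D(-(m+1)D)\to\Omega^i_{\cY_0}|_D(-mD)\to\Omega^i_D(-mD)\to0,
\]
gives $H^j(D,\Omega^i_D(-mD))=0$ for $i+j<n-1$ and $m\geq1$. The kernel of the surjection $\Omega^i_{\cY_0}\to\Omega^i_D$ is an extension of $\Omega^{i-1}_D(-D)$ by $\Omega^i_{\cY_0}(-D)$. So its $H^j$ vanishes for $i+j<n$, and the cones lie in degrees $\geq n-1$.
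\end{proof}

\begin{proof}[Proof of Theorem \ref{example}]
Let $\mathbb{P}$ be the projective space of a sum of sufficiently many copies of $W[G]$. It has a $G$-fixed $W$-point. It contains a $G$-stable smooth complete intersection $\cY$ of relative dimension $p+2$ on which $G$ acts freely; see \cite{Se} and \cite[2.7--2.9]{BMS}. Below its dimension, a smooth complete intersection has the Hodge cohomology of the ambient space \cite[Th\'eor\`eme 1.5]{De}. So $\cY\to\mathbb{P}$ is good, and by the K\"unneth formula so is $\cA\times\cY\to\cA\times\mathbb{P}$.

The fixed point makes $[\cA/G]$ a retract of $[(\cA\times\mathbb{P})/G]$. Hence the non-surjectivity in Proposition \ref{stack} passes to the latter stack, and then to the smooth projective scheme $(\cA\times\cY)/G$. Applying Lemma \ref{lefschetz} repeatedly, we arrive at a smooth projective $\cX$ of relative dimension $p+1$ for which
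\[
\rho\colon H^p_{\dR}(\cX/W)\longrightarrow H^p(\cX,\cO_\cX)
\]
is not surjective.

Being defined over $W$, the scheme $\cX$ lifts to $\mathfrak{S}$. So its Hodge filtration is $p$-pure, by Theorem \ref{truncated}(1). By Proposition \ref{pure}(1), $\rho$ maps the torsion submodule onto the torsion submodule. By Nakayama's lemma, the image of $H^p_{\dR}(\cX/W)$ in $H^p(\cX,\cO_\cX)_{\tf}/p$ is then a proper subspace. Its dimension is thus less than $h^{0,p}(X)$.

It remains to identify this dimension. We have $H^p_{\dR}(\cX/W)=H^p_{\crys}(\cX_0/W)$, and $\Fil^1$ is the kernel of $\rho_0\colon H^p_{\dR}(\cX_0/k)\to H^p(\cX_0,\cO_{\cX_0})$. So
\[
\gr^0(Z^p/B^p_\infty)=\rho_0(Z^p)/\rho_0(B^p_\infty).
\]
Inside $H^p(\cX,\cO_\cX)/p\subset H^p(\cX_0,\cO_{\cX_0})$, the numerator is the image of $\rho$ and the denominator is the image of $H^p(\cX,\cO_\cX)_{\tor}$. The quotient is therefore the proper subspace found above, and $\mathfrak{h}^{0,p}(\cX_0)<h^{0,p}(X)$.
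\end{proof}

\end{document}
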